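\documentclass[a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}
\usepackage{hyperref}

\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{cor}[theo]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\numberwithin{equation}{section}

\newcommand\R{\mathbb R}
\newcommand\C{\mathbb C}
\newcommand\Sp{\mathbb S^2}
\newcommand\cA{\mathcal A}
\newcommand\cH{\mathcal H}
\newcommand\cM{\mathcal M}
\newcommand\cE{\mathcal E}
\newcommand\cO{\mathcal O}
\newcommand\cN{\mathcal N}
\newcommand\fS{\mathfrak S}
\newcommand\fs{\mathfrak s}
\newcommand\fF{\mathfrak F}
\newcommand\uo{u_{\mathrm{out}}}
\newcommand\ui{u_{\mathrm{in}}}
\newcommand\tw{\tilde\omega}
\newcommand\eps{\varepsilon}
\newcommand\be{\mathbf e}
\newcommand\nrm[1]{\lVert#1\rVert}
\newcommand\jap[1]{\langle#1\rangle}
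\DeclareMathOperator\supp{supp}
\DeclareMathOperator\diag{diag}

\begin{document}

\title{The Hawking effect for the Dirac equation in Kerr-Newman-Anti-de Sitter space-time}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove the Hawking effect for massive charged Dirac fields on all subextremal Kerr-Newman-Anti-de Sitter space-times: the two-point function of every Hadamard state converges to the thermal one. Where the Killing generator of the horizon is timelike, the renormalized stress-energy tensor converges too. Where it is spacelike, this tensor grows like $(\log t)^4$, and we compute the coefficient. The energy of the radiation thus reaches an equilibrium if and only if the Hawking-Reall bound holds.
\end{abstract}

\setcounter{tocdepth}{1}\tableofcontents

\section{Introduction}

This paper determines what becomes, at late times, of a quantized Dirac field outside a rotating black hole with negative cosmological constant.

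S. Hawking predicted in 1975 that a black hole formed by collapse radiates at the temperature $\kappa/2\pi$, where $\kappa$ is its surface gravity \cite{Haw}. K. Fredenhagen and R. Haag traced this effect to the short distance behavior of the state at the horizon \cite{FH}. Proofs based on scattering theory were given by A. Bachelot \cite{Ba99,Ba00} and, for fermions and rotating black holes, by D. H\"afner \cite{Ha}. A. Drouot obtained a rate of convergence in Schwarzschild-de Sitter space-time \cite{Dr}. The limit is the Unruh state. Its Hadamard property was proved in \cite{DMP,HWZ} for scalar fields in spherical symmetry and in \cite{GHW,HK} for massless fermions on Kerr. In all these works the radiation escapes, to infinity or through a cosmological horizon.

In Anti-de Sitter space the radiation is reflected, and one expects it to come to equilibrium with the black hole \cite{HP}. The classical Dirac equation was studied in this setting by A. Bachelot \cite{Ba08} and by F. Belgiorno and S. Cacciatori \cite{BC}. G. Idelon-Riton proved asymptotic completeness in Schwarzschild-Anti-de Sitter space-time \cite{IR}, naming the Hawking effect as a main motivation for such results. Two obstacles remain on the way to the quantum problem. The first is stable trapping, which makes the decay of classical fields only logarithmic \cite{HS1,HS2,IR2}. The second is rotation. The generator $K$ of the horizon is timelike in the whole exterior only under the Hawking-Reall bound \cite{HR}. Beyond it, scalar fields can grow exponentially \cite{Do}, and a state which is thermal for $K$ is singular where $K$ is spacelike (see \cite{PSV}, and \cite{CDNOW} for numerical evidence for fermions on Kerr). Classical Dirac fields are not amplified. T. Hartman, W. Song and A. Strominger argued, by WKB methods on Kerr, that the bound superradiant modes of a fermion form a Fermi sea instead \cite{HSS}; see also \cite{CM}. They list among the open issues the rate at which this state is approached after a collapse.

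\medskip
We now state our results; complete definitions are given in Sections 2 and 3. The cosmological constant is $-3$. The black hole is subextremal, with rotation parameter $0\le a<1$ and radius $r_+$. The field has any mass and any charge, and satisfies a reflecting boundary condition. We work in the future $\cM$ of a spacelike hypersurface which crosses the future horizon, and $\cE$ is the part of $\cM$ outside the horizon. We write $z^t$ and $f^t$ for the translates by the time $t$ of a point and of a test spinor. If $\Lambda$ is the two-point function of a state, we put $\Lambda_t(f,f')=\Lambda(f^t,f'^t)$.

A state is called Hadamard if it satisfies the usual microlocal condition in $\cM$ and its analogue at the conformal boundary (Definition \ref{def:had}). No symmetry of the state is assumed. The ground state of a star which later collapses is an example (Proposition \ref{prop:star}). Let $\mathbf T$ be the renormalized stress-energy tensor of the state, and let $\Lambda_\beta$ be the thermal two-point function for $K$ at the inverse temperature $\beta=2\pi/\kappa$, defined in \eqref{eq:kms}.

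\begin{theo}[Hawking effect]\label{th:1}
For every Hadamard state, all test spinors $f,f'$ on $\cE$ and all $k$,
\[
\Lambda_t(f,f')-\Lambda_\beta(f,f')=O\big((\log t)^{-k}\big),\qquad t\to+\infty .
\]
Let $\mathcal T\subset\cE$ be the set where $K$ is timelike. On $\mathcal T\times\mathcal T$ the kernel of $\Lambda_t-\Lambda_\beta$ is smooth, and it is $O((\log t)^{-k})$ in $C^\infty_{\mathrm{loc}}$ for all $k$. In particular, for $z\in\mathcal T$, $\mathbf T(z^t)$ converges at this rate to the stress-energy tensor of $\Lambda_\beta$.
\end{theo}

To describe what happens outside $\mathcal T$, let $\fS(\zeta)$ be the tunnelling action \eqref{eq:action} of a null covector $\zeta$. It is an explicit elliptic integral, homogeneous of degree one in $\zeta$. The Fermi sea at $z\in\cE$ is the bounded set
\[
\fF_z=\{\zeta\in T_z^*\cE\ \text{null and future directed}:\ \zeta(K)>0,\ 2\fS(\zeta)<1\}.
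\]
The condition $\zeta(K)>0$ says that the energy of $\zeta$ with respect to $K$ is negative. Let $d\varsigma_z$ be the measure on the null cone given by $d^3\zeta/|\zeta_0|$ in an orthonormal frame.

\begin{theo}[Asymptotic stress-energy tensor]\label{th:2}
For every Hadamard state and every $z\in\cE$,
\[
\lim_{t\to+\infty}\frac{\mathbf T(z^t)}{(\log t)^4}=\frac{4}{(2\pi)^3}\int_{\fF_z}\zeta\otimes\zeta\,d\varsigma_z(\zeta).
\]
The limit does not depend on the state, nor on the mass and charge of the field. It is nonzero, with positive energy density for all observers, if and only if $K$ is spacelike at $z$.
\end{theo}

\begin{cor}\label{cor}
If $r_+^2\ge a$, the stress-energy tensor of every Hadamard state converges in all of $\cE$. If $r_+^2<a$, there is an open set on which the energy density of every Hadamard state tends to $+\infty$; in particular no Hadamard state on $\cM$ is stationary.
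\end{cor}

The second case occurs, for instance, for the uncharged black hole with $a=1/10$ and $r_+=1/5$. This instability is purely quantum: classical solutions with $H^1$ data of compact support decay locally like $1/\log t$ for all parameters (Proposition \ref{prop:decay}). Throughout the paper the metric is fixed, and we do not study back-reaction.

Several ideas in the proofs are borrowed. The thermal factor comes from analytic continuation around the horizon, as in \cite{DaRu,Un}, combined with the short distance argument of \cite{FH}. Trading exponential bounds in the frequency for logarithms in time goes back to N. Burq \cite{Bu}. The main new point is Proposition \ref{prop:main}. It controls the Hadamard condition uniformly in time, and finds, with the sharp exponent, the time at which a superradiant mode passes from empty to occupied.

\medskip
The plan is the following.

Section 2 describes the geometry, the potential barriers met by null geodesics, and the Dirac equation on both sides of the horizon.

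Section 3 defines Hadamard states and shows that a collapse produces one.

Section 4 contains the estimates on the radial equation and a representation of the solutions.

Section 5 proves the Hawking effect, with an error term, for sources of bounded frequency.

Section 6 proves the propagation estimates at high frequency.

Section 7 deduces Theorems \ref{th:1} and \ref{th:2}.

\section{The Kerr-Newman-Anti-de Sitter space-time and the Dirac equation}

We first collect the geometric facts that we need. We then write the Dirac equation outside the black hole and extend it through the future horizon.

\subsection{The space-time}

Let $M>0$, $0\le a<1$, $Q\in\R$, and
\[
\Xi=1-a^2,\quad \rho^2=r^2+a^2\cos^2\theta,\quad \Delta_\theta=1-a^2\cos^2\theta,\quad \Delta=(r^2+a^2)(1+r^2)-2Mr+Q^2 .
\]
We assume that $\Delta$ has a largest real root $r_+>0$ and that this root is simple. For $r>r_+$ the metric is
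\[
\mathbf g=-\frac{\Delta}{\rho^2}\Big(dt-\frac{a\sin^2\theta}{\Xi}d\varphi\Big)^2+\frac{\rho^2}{\Delta}dr^2+\frac{\rho^2}{\Delta_\theta}d\theta^2+\frac{\Delta_\theta\sin^2\theta}{\rho^2}\Big(a\,dt-\frac{r^2+a^2}{\Xi}d\varphi\Big)^2,
\]
and the electromagnetic potential is $-Qr\rho^{-2}(dt-a\Xi^{-1}\sin^2\theta\,d\varphi)$. If $e$ is the charge of the field, we set
\[
A=\frac{\sqrt\Delta}{r^2+a^2},\qquad w=\frac{a\Xi}{r^2+a^2},\qquad q=\frac{eQr}{r^2+a^2},\qquad \kappa=\frac{\Delta'(r_+)}{2(r_+^2+a^2)},
\]
and $w_+=w(r_+)$, $q_+=q(r_+)$. The vector field $\partial_t+w\partial_\varphi$ is timelike and future directed, and $\partial_t$ is timelike for large $r$. The horizon is generated by $K=\partial_t+w_+\partial_\varphi$.

We use two radial coordinates. The first is defined by $dy=dr/(r^2+a^2)$ and $y(r_+)=0$. The function $\alpha(y)=A^2$ is analytic near $0$, and $\alpha=2\kappa y+O(y^2)$. The second is defined by $dx=dy/\alpha$ and $y=e^{2\kappa x}(1+O(y))$. It ranges over $]-\infty,x_\infty[$, and $d:=x_\infty-x=r^{-1}+O(r^{-3})$. Functions of the radius will be written in terms of $r$, $x$ or $y$ indifferently.

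The polynomial $\Delta_1=\Delta-(r^2-r_+^2)^2$ is quadratic and convex, with $\Delta_1(r_+)=0$ and $\Delta_1'(r_+)>0$. Hence
\begin{equation}\label{eq:D1}
0<(r-r_+)\Delta_1'\le2\Delta_1\qquad\text{for }r>r_+ .
\end{equation}

\begin{lem}\label{lem:K}
$K$ is timelike for $r>r_+$ close to $r_+$. It is timelike in the whole exterior if $r_+^2\ge a$. Otherwise it is spacelike near the equator for large $r$.
\end{lem}

\begin{proof}
This follows from $\Delta>(r^2-r_+^2)^2$ and
\[
\rho^2(r_+^2+a^2)^2\,\mathbf g(K,K)=-\Delta\,(r_+^2+a^2\cos^2\theta)^2+a^2\Delta_\theta\sin^2\theta\,(r^2-r_+^2)^2 .\qedhere
\]
\end{proof}

To a covector $\zeta$ we associate $\omega=-\zeta(\partial_t)$, $m=\zeta(\partial_\varphi)$ and
\[
\lambda=\Big(\Delta_\theta\,\zeta(\partial_\theta)^2+\frac1{\Delta_\theta}\Big(\frac{\Xi m}{\sin\theta}-a\omega\sin\theta\Big)^2\Big)^{1/2},\qquad p_0(r)=\omega-m\,w(r).
\]
The function $p_0$ is monotone on $[r_+,\infty]$, and $p_0(r_+)=-\zeta(K)$. The covector is null if $p_0^2=\zeta(\partial_x)^2+\lambda^2A^2$ at its base point, and it is then future directed if $p_0>0$ there. We define
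\begin{equation}\label{eq:action}
\nu=(\lambda^2A^2-p_0^2)_+^{1/2},\qquad \fs(x)=\int_{-\infty}^x\nu\,dx',\qquad \fS(\zeta)=\fs(x_\infty).
\end{equation}
The function $\fS$ is continuous and homogeneous of degree one.

\begin{lem}\label{lem:barrier}
Let $\zeta$ be null and future directed at the radius $r_0$, and suppose that $p_0(r_1)=0$ for some $r_1\in[r_+,\infty]$.
\begin{enumerate}
\item[a)] If $\zeta(K)<0$, then $r_1>r_0$, $\nu=0$ on $]r_+,r_0]$, and $\nu>0$ just to the left of $r_1$.
\item[b)] If $\zeta(K)\ge0$, then $r_1<r_0$ and $p_0>0$ on $]r_1,\infty]$. The set $\{\nu>0\}$ is an interval contained in $]r_+,r_0[$, and $\nu>0$ just to the right of $r_1$. In particular $\fS(\zeta)>0$.
\end{enumerate}
\end{lem}

\begin{proof}
We have $m\neq0$ and $\omega=mw(r_1)$, so $\lambda\ge\Xi|m|-a|\omega|>0$. The function $(r^2+a^2)p_0$ equals $\omega(r^2-r_1^2)$ if $r_1<\infty$ and is constant otherwise. Since $\Delta$ increases, $A/|p_0|$ increases on $]r_+,r_1[$. It decreases on $]r_1,\infty[$, because by \eqref{eq:D1}
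\[
4r\Delta-(r^2-r_1^2)\Delta'\ge4r\Delta-(r^2-r_+^2)\Delta'=4r\Delta_1-(r^2-r_+^2)\Delta_1'>0 .
\]
It is unbounded near $r_1$, and $\lambda A\le p_0$ at $r_0$. Both statements follow.
\end{proof}

\subsection{The Dirac equation in the exterior}

We write $D=-i\partial$ and $J=D_\varphi$. Chandrasekhar's transformation consists of the choice of Carter's frame, a chiral rotation and a multiplication by a positive function, all independent of $t$ and $\varphi$. It turns the Dirac operator of mass $\mu$ into (see \cite{BC}, up to a change of basis and of normalization)
\begin{equation}\label{eq:L}
L=D_t+wJ+q+\sigma_3D_x+A\sigma_1\cA+\mu rA\sigma_2,\qquad \cA=\mathcal D+\mathsf c\,D_t-a\mu\cos\theta\,\sigma_3' .
\end{equation}
It acts on $\C^2$-valued spinors on $\Sp$. The Pauli matrices $\sigma_j$ act on $\C^2$ and the $\sigma_j'$ on the spinors. The operator $\mathcal D$ is the Dirac operator of the smooth metric $d\theta^2/\Delta_\theta+\Delta_\theta\Xi^{-2}\sin^2\theta\,d\varphi^2$, and $\mathsf c=a\Delta_\theta^{-1/2}\sin\theta\,\sigma_2'$ is Clifford multiplication by a smooth vector field, with $|\mathsf c|\le a$. The operator $L$ is symmetric for the measure $dt\,dx\,d\sigma$, where $d\sigma$ is the area element of the sphere. The operators $i\partial_t$, $J$ and $\cA$ commute. Replacing $i\partial_t$ by a real number $\omega$ gives a self-adjoint elliptic operator $\cA(\omega)$ on $\Sp$. The principal symbol of $\cA^2$ is the scalar $\lambda^2$.

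Write $L=\Theta D_t+H_0$ with $\Theta=1+A\sigma_1\mathsf c$. For $r\ge r_+$ we have $Q^2<2Mr$, so $a^2A^2\le a^2(1+r_+^2)/(r_+^2+a^2)<1$ and $\Theta$ is uniformly positive. Let $\cH$ be $L^2(dx\,d\sigma)$ with the scalar product $\int\psi^*\Theta\psi'$.

Near infinity $rA=d^{-1}+O(1)$, and the solutions of $(\sigma_3D_x+\mu d^{-1}\sigma_2)u=0$ are spanned by $d^{\pm\mu}\be_\pm$, where $\sigma_1\be_\pm=\pm\be_\pm$. We allow any $\mu>-1/2$ and impose
\begin{equation}\label{eq:bc}
d^{\mu}(1-\sigma_1)u\to0\qquad\text{as }d\to0 .
\end{equation}
For $\mu\ge1/2$ this is automatic on the maximal domain. A negative $\mu$ describes the field of mass $|\mu|<1/2$ with the opposite bag condition, so the dynamics of \cite{IR} is included. By Weyl's alternative, $\sigma_3D_x+\mu rA\sigma_2+\lambda A\sigma_1$ is self-adjoint under \eqref{eq:bc} for each real $\lambda$, on a domain independent of $\lambda$. On an eigenspace of $J$, the operator $H_0$ is a bounded perturbation of the direct sum of these operators over the eigenvalues of $\mathcal D$. Thus $H=\Theta^{-1}H_0$ is self-adjoint on $\cH$ and commutes with $J$.

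For a source $F\in L^1_tL^2$, the advanced solution of $L\psi=F$ is
\[
\psi(t)=-i\int_t^\infty e^{-i(t-s)H}\Theta^{-1}F(s)\,ds,\qquad\text{and we put}\quad GF=\lim_{t\to-\infty}e^{itH}\psi(t).
\]
The thermal two-point function is
\begin{equation}\label{eq:kms}
\Lambda_\beta(f,f')=\langle Gf,N_\beta Gf'\rangle,\qquad N_\beta=\big(1+e^{\beta(H-w_+J-q_+)}\big)^{-1},\qquad\beta=2\pi/\kappa .
\end{equation}

\subsection{Extension through the future horizon}

Let $\int w$ and $\int q$ be the primitives in $x$ which equal $w_+x+o(1)$ and $q_+x+o(1)$ at $-\infty$. Put $v=t+x$, $\varphi^*=\varphi+\int w$ and $\psi=e^{i\int q}\diag(A,1)\psi^\sharp$. In the coordinates $(v,y,\theta,\varphi^*)$, with the measure $dv\,dy\,d\sigma$, the operator becomes
\begin{equation}\label{eq:sharp}
L^\sharp=\begin{pmatrix}2(D_v+wJ+q)+\frac12(\alpha D_y+D_y\alpha)&\cA-i\mu r\\ \cA+i\mu r&-D_y\end{pmatrix}.
\end{equation}
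It extends analytically to $y>-y_0$ for a small $y_0>0$. The vector field $-\partial_y$ is null and future directed.

Let $t^*=v-\eta(y)$. The coefficient of $D_{t^*}$ in $L^\sharp$ is
\[
\Theta^\sharp=\begin{pmatrix}2-\alpha\eta'&\mathsf c\\ \mathsf c&\eta'\end{pmatrix}.
\]
It is positive for $\eta'=1/\alpha$ in the exterior and for $\eta'=1$ near $y=0$. By convexity we can choose $\eta$ with $\Theta^\sharp>0$, such that $\eta=y+\eta_0$ near $[-y_0,0]$ and $t^*=t$ for large $r$. Let $\Sigma_s=\{t^*=s,\ y>-y_0\}$, with the norm $\nrm{\psi}^2_{\Sigma_s}=\int\psi^{\sharp*}\Theta^\sharp\psi^\sharp\,dy\,d\sigma$, and let
\[
\cM=\{t^*>0,\ y>-y_0\},\qquad \cE=\cM\cap\{y>0\}.
\]

The system is symmetric hyperbolic and $y=-y_0$ is spacelike. By finite speed of propagation, its local solutions can be glued to $e^{-itH}$. This gives isometric backward evolutions $L^2(\Sigma_s)\to L^2(\Sigma_{s'})$ for $s'\le s$. We denote by $SF\in L^2(\Sigma_0)$ the restriction to $\Sigma_0$ of the advanced solution with source $F$. For $\chi_0\in C_0^\infty(]0,\infty[)$, Duhamel's formula gives
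\begin{equation}\label{eq:S}
\nrm{S(\chi_0(t^*)\Theta^\sharp\phi)}\le\int|\chi_0(s)|\,\nrm{\phi}_{\Sigma_s}\,ds .
\end{equation}
If $\int\chi_0=1$, and if $\phi$ solves the homogeneous equation from $\Sigma_0$ up to the end of the support of $\chi_0$, then
\begin{equation}\label{eq:S2}
S(i\chi_0\Theta^\sharp\phi)=\phi|_{\Sigma_0}.
\end{equation}
For a source in the exterior, the advanced solution is the one of the previous subsection, extended by zero to $y<0$. Conservation of the current gives
\begin{equation}\label{eq:SG}
\langle Sf^t,Sf'^t\rangle=\langle Gf,Gf'\rangle\qquad\text{for } f,f'\in C_0^\infty(\cE),\ t\ge0 .
\end{equation}

\section{Hadamard states}

In this section we define the class of states, put the Hadamard condition in the form in which it will be used, and give examples.

A state of the algebra of canonical anticommutation relations over $L^2(\Sigma_0)$ determines an operator $0\le N\le1$, its one-particle density. Its two-point function is $\Lambda(f,f')=\langle Sf,NSf'\rangle$. We write $N_+=N$, $N_-=1-N$ and $\varpi_k(\tau)=(1+\max(\tau,0))^{-k}$.

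\begin{defi}\label{def:had}
The state is \emph{Hadamard} if the following two conditions hold for both signs.
\begin{enumerate}
\item[(H1)] Let $\chi\in C_0^\infty(\cM)$ be supported in a chart and let $\mathbf s$ be a constant spinor. Then $\nrm{N_\pm^{1/2}S(\chi e^{i\zeta\cdot z}\mathbf s)}=O(|\zeta|^{-\infty})$ in every closed cone which contains no $\zeta$ such that $\mp\zeta$ is null and future directed at a point of $\supp\chi$.
\item[(H2)] There is a large $R_0$ such that, for all $\chi\in C_0^\infty(]0,\infty[)$, all $k$ and all $f\in L^2$ supported in $r\ge R_0$,
\[
\nrm{N_\pm^{1/2}S(\chi(t)f)}\le C_{\chi,k}\nrm{\varpi_k(\pm i\partial_t)f}_{L^2}.
\]
\end{enumerate}
\end{defi}

Condition (H1) is the usual Hadamard condition \cite{SV}, written for vector-valued distributions as in \cite{SVW}. Condition (H2) asks for the same property uniformly up to the conformal boundary, in the spirit of \cite{Wr}.

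The kernel of $W_t=\Lambda_t-\Lambda$ is smooth. Renormalization commutes with time translations. Therefore $\mathbf T(z^t)-\mathbf T(z)$ is obtained by applying the classical expression of the stress-energy tensor, which is of first order, to $W_t$ at the point $(z,z)$. The same holds for the difference of any two Hadamard states. This is all that we use about $\mathbf T$.

\begin{lem}\label{lem:X}
Assume (H1). Let $\chi\in C_0^\infty(\cM)$ be matrix valued. Let $X$ be a combination of $\partial_v,\partial_{\varphi^*},\partial_y$ with constant real coefficients which is timelike and future directed on $\supp\chi$. Then, for all $k$ and all $f\in L^2(\R_v\times\R_y\times\Sp)$,
\[
\nrm{N_\pm^{1/2}S(\chi f)}\le C_k\nrm{\varpi_k(\pm iX)f}_{L^2}.
\]
\end{lem}

\begin{proof}
By a partition of unity we may work in a chart, and in a spinor frame, in which $X$ is a coordinate derivative. Cutoffs in the other coordinates commute with $X$. Split the Fourier transform of $f$ according to the sign of $\mp\zeta(X)$, which is the symbol of $\pm iX$. On the closed half-space where it is nonnegative, (H1) gives rapid decay. On the other half-space $\varpi_k=1$, and $f\mapsto S(\chi f)$ is bounded on $L^2$.
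\end{proof}

By a \emph{collapse} we mean a smooth Lorentzian metric and a potential on $\R_{t^*}\times\R^3$, with spacelike slices, with two properties. They coincide with those of the black hole on $\overline\cM$, and for large $r$ at all times. For $t^*\le-1$, they are invariant under $\partial_{t^*}$, which is timelike there. Collapses exist, since lapse, shift and spatial metric can be interpolated linearly. The next proof is a version of the deformation argument of \cite{FNW}.

\begin{prop}\label{prop:star}
In a collapse, the ground state of the region $t^*\le-1$ induces a Hadamard state on $\cM$.
\end{prop}

\begin{proof}
Gluing gives a unitary evolution as before. Let $H'$ be its generator for $t^*\le-1$, so that $N=1_{]-\infty,0[}(H')$. In this proof $S$ takes values in the data at $t^*=-1$. For any self-adjoint operator $B$ and $\chi\in C_0^\infty(\R)$,
\begin{equation}\label{eq:B}
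\Big\|\varpi_k(\pm B)\int e^{isB}\chi(s)f(s)\,ds\Big\|\le C\nrm{\varpi_{k+1}(\pm i\partial_t)f}_{L^2}.
\end{equation}
Indeed, the part of $f$ with frequencies $\pm\omega\le0$ is handled by the $L^2$ bound. For the other part we write the integral as $(2\pi)^{-1}\int\hat\chi(B-\omega)\hat f(\omega)\,d\omega$, where $\hat f(\omega)=\int e^{i\omega t}f\,dt$. Taking $B=H'$ gives the estimate of (H2) for $t^*<-1$, with no restriction on $r$. This implies (H1) there, because $\partial_{t^*}$ is timelike and $SL=0$.

Suppose that (H1) and (H2) hold for $t^*<s$. Let $\eps>0$ be small, depending only on the geometry in $r\ge R_0$. Let $\chi f$ be supported in $|t-s|<\eps$ and $r\ge R_0+1$. By finite speed of propagation and \eqref{eq:S2}, we have $S(\chi f)=S(i\chi_0\Theta e^{-itH}G(\chi f))$, where $\chi_0$ is supported in $]s-3\eps,s-2\eps[$, and the new source is supported in $r\ge R_0$. Write $\chi_0=(\chi_0/\varrho)\varrho$, with $\varrho$ a Schwartz function of compact spectrum which does not vanish on $\supp\chi_0$. Then (H2) in the past, together with \eqref{eq:B} for $B=H$, gives (H2), hence (H1), in $t<s+\eps$, $r\ge R_0+1$.

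For $r\le R_0+2$, the propagation of singularities \cite{DH} gives (H1) up to the time $s+\eps$, since the null geodesics involved do not reach infinity in the time $2\eps$. The proof of Lemma \ref{lem:X} then gives (H2) for $R_0\le r\le R_0+1$. We conclude by iteration.
\end{proof}

\section{Study of the radial equation}

In this section $n$ is a large parameter, and $(\omega,m,\lambda)$ are real frequencies of size $O(n)$. We bound the solutions of the separated equation and use them to represent advanced solutions. The symbol $\partial^j$ denotes any derivative of order $j$ in $(\omega,\lambda)$. Constants in exponents never depend on the number of derivatives.

\subsection{Radial solutions}

Put $p=\omega-mw-q$ and $\tw=p(r_+)$. On an eigenspinor of $\cA(\omega)$ and $J$, the equation $L\psi=0$ becomes
\begin{equation}\label{eq:ode}
u'=(ip\sigma_3+\lambda A\sigma_2-\mu rA\sigma_1)u,\qquad {}'=d/dx .
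\end{equation}
For two solutions, $u_1^*\sigma_3u_2$ is constant, and $u\mapsto\sigma_1\bar u$ preserves solutions. Let $\be_1=(1,0)$.

\begin{lem}\label{lem:jost}
Fix $x_0$. There are solutions $\uo$, $\ui=\sigma_1\bar u_{\mathrm{out}}$ and $u_\infty$, the last one satisfying \eqref{eq:bc}, such that
\begin{align}
|\partial^j(e^{-i\tw x}\uo-\be_1)|&\le C_j\big(\exp(Cne^{\kappa x})-1\big),&& x\le x_0,\label{eq:jost}\\
|\partial^j(d^{-\mu}u_\infty-\be_+)|&\le C_j(e^{Cnd}-1),&& x\ge x_0,\label{eq:inf}\\
|u_\infty|&\ge C^{-1}n^{-C}e^{-Cnd},&& x\ge x_0,\ d\ge1/n .\label{eq:inflow}
\end{align}
Moreover $u_\infty=c_1\uo+c_2\ui$, with $c_1=\uo^*\sigma_3u_\infty$ and $|c_1|=|c_2|\ge e^{-Cn}$.
\end{lem}

\begin{proof}
The function $\phi=e^{-i\tw x}\uo$ is defined by the Volterra equation
\[
\phi(x)=\be_1+\int_{-\infty}^x\diag(1,e^{-2i\tw(x-s)})V(s)\phi(s)\,ds,\qquad |V(s)|\le Cne^{\kappa s}.
\]
The iteration converges for $|\operatorname{Im}\omega|,|\operatorname{Im}\lambda|\le\kappa/4$, and Cauchy's estimates give \eqref{eq:jost}. In the basis $\be_\pm$, the function $\phi=d^{-\mu}u_\infty$ is defined by
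\[
\phi(d)=\be_++\int_0^d\diag(1,(s/d)^{2\mu})V(s)\phi(s)\,ds,\qquad|V|\le Cn .
\]
Since $2\mu>-1$, the $l$-th iterate is bounded by $(Cnd)^l/l!$, also for complex parameters. This gives \eqref{eq:inf}. In particular $|\phi|\ge1/2$ at $d=c/n$ for a small $c$, and Gronwall's lemma gives \eqref{eq:inflow}. Finally $u_\infty^*\sigma_3u_\infty=O(d^{2\mu+1})$ is constant, hence zero. So $|c_1|=|c_2|$, and the lower bound follows from \eqref{eq:jost} and \eqref{eq:inflow} at $x_0$.
\end{proof}

We put $u=u_\infty/c_1$. The next lemma gives the sharp exponents.

\begin{lem}\label{lem:sharp}
Fix a covector $\zeta_0$, and let $\nu,\fs$ be given by \eqref{eq:action}. Fix $\eps>0$ and a compact interval $I'$. There is a neighborhood $\cO$ of the two points $(\omega,m,\pm\lambda)(\zeta_0)$ such that the following holds for frequencies in $n\cO$.
\begin{enumerate}
\item[a)] $|\partial^j\uo|\le C_je^{n(\fs+\eps)}$ on $I'$.
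\item[b)] If $\{\nu>0\}$ is an interval containing $I'$, then $|\uo|\ge C^{-1}e^{n(\fs-\eps)}$ on $I'$.
\item[c)] If $\nu>0$ on $I'$ and $I$ is a compact subinterval of its interior, then $\nrm{u}_{L^2(I)}\le Ce^{-cn}\nrm{u}_{L^2(I')}$, with $c>0$ independent of $\eps$.
\end{enumerate}
\end{lem}

\begin{proof}
We treat the point with $\lambda\ge0$; the other is similar. On a compact interval, the matrix in \eqref{eq:ode} is $n(\mathsf M(x)+o(1))$ as $\cO$ shrinks and $n\to\infty$, where $\mathsf M=ip_0\sigma_3+\lambda(\zeta_0)A\sigma_2$. The eigenvalues of $\mathsf M$ have real parts $\pm\nu$. It is enough to prove a) and b) with $C\eps$ in place of $\eps$.

a) Choose $x_-$ so negative that \eqref{eq:jost} is bounded by $C_je^{\eps n}$ at $x_-$. For each $x$ there is a Hermitian norm for which $\operatorname{Re}\langle\mathsf M(x)\phi,\phi\rangle\le(\nu(x)+\eps)|\phi|^2$. The same norm works near $x$, with $2\eps$. Finitely many such norms cover the interval from $x_-$ to the end of $I'$, and we apply Gronwall's lemma in each. Bounded complex perturbations of $(\omega,\lambda)$ are allowed, which gives the derivatives.

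b) Choose $x_-\in\{\nu>0\}$, to the left of $I'$, with $\fs(x_-)\le\eps$. Diagonalize $\mathsf M$ smoothly from $x_-$ to the end of $I'$. If $\cO$ is small, the components $\phi_\pm$ of a solution in this frame satisfy $(|\phi_+|^2-|\phi_-|^2)'\ge2n\max(\nu-\eps,0)(|\phi_+|^2+|\phi_-|^2)$. So there is a solution of norm one at $x_-$ which is at least $C^{-1}e^{n(\fs-C\eps)}$ on $I'$. By a), its coefficients on $\uo$ and $\ui$ are $O(e^{2\eps n})$. Since $|\ui|=|\uo|$, the claim follows.

c) From \eqref{eq:ode}, $(u^*\sigma_2u)'=2\lambda A|u|^2-2p\,u^*\sigma_1u\ge2c'n|u|^2$ on $I'$, with $c'>0$. Multiply by $\vartheta=e^{c'n\operatorname{dist}(x,\partial I')}-1$ and integrate by parts. As $|\vartheta'|\le c'n(\vartheta+1)$, we get $\int_{I'}\vartheta|u|^2\le\int_{I'}|u|^2$.
\end{proof}

\begin{lem}\label{lem:holo}
Let $\gamma=-\frac12+i\tw/\kappa$. In the variables of \eqref{eq:sharp}, the radial part of the solution given by $\uo$ is $(2\kappa)^{-1/2}y^\gamma h(y)$. The function $h$ is holomorphic in a fixed disc around $0$, with $h(0)=\be_1$ and $|h(y)|\le e^{Cn|y|^{1/2}}$.
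\end{lem}

\begin{proof}
The separated form of \eqref{eq:sharp} is
\[
\alpha\,\partial_y\phi_1=(2ip-\tfrac12\partial_y\alpha)\phi_1-i(\lambda-i\mu r)\phi_2,\qquad\partial_y\phi_2=i(\lambda+i\mu r)\phi_1 .
\]
It has a regular singularity at $0$, with exponents $\gamma$ and $0$, whose difference is not an integer. This gives $h$, with $h_2=O(y)$. Comparing the behaviors as $x\to-\infty$ identifies the solution with $\uo$. On a ray from the origin, $|y^\gamma|$ is a constant times $|y|^{-1/2}$. Hence $Z=|h_1|+|y|^{-1/2}|h_2|$ satisfies $dZ/d|y|\le Cn|y|^{-1/2}Z$ and $Z(0)=1$.
\end{proof}

\subsection{Representation of advanced solutions}

Let $\Phi(\omega,\lambda)$ be smooth, supported in $|\lambda|\le Cn$, with values in the bounded operators between two Hilbert spaces. We write $\Phi(\omega,\cA(\omega))$ as a superposition of the operators $e^{i\tau\cA(\omega)}$, by Fourier transform in $\lambda$. Duhamel's formula gives $\nrm{\partial_\omega^je^{i\tau\cA(\omega)}}\le|\tau|^j$, so
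\begin{equation}\label{eq:fc}
\nrm{\partial_\omega^k\Phi(\omega,\cA(\omega))}\le C_k\,n\max_{j\le k+2}\sup\nrm{\partial^j\Phi}.
\end{equation}
For $g\in C_0^\infty(\R^3)$ put $g_n=g(i\partial_t/n,J/n,\cA/n)$. The same argument and scaling show that the $k$-th derivative of $g_n$ in $\omega$ is $O(n^{-k})$. So $g_n$ is bounded, uniformly in $n$, for each norm $\nrm{\jap t^k\cdot}_{L^2}$.

A \emph{source of size $n$} is a function $F=g_nf$, where $g$ is fixed, $f$ is supported in a fixed compact radial interval $I_0$, and $\nrm{\jap t^kf}_{L^2}\le C_k$ for all $k$. A \emph{time scale} for $F$ is a number $T\in[n,e^{Cn}]$ such that
\begin{equation}\label{eq:T}
|\partial^jc_1|\le C_jT|c_1|\qquad\text{on }n\supp g,\text{ for all }j .
\end{equation}
By Lemma \ref{lem:jost}, $T=e^{Cn}$ is always a time scale if $C$ is large.

In the following formulas, $\hat F(\omega)=\int e^{i\omega t}F\,dt$, and $(m,\lambda)$ is replaced by $(J,\cA(\omega))$:
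\begin{gather*}
b=-i\int u^*\hat F\,dx,\qquad\tilde b=-i\,\overline{c_2/c_1}\int\ui^*\hat F\,dx,\\
U(x)=\uo(x)b+i\int_{-\infty}^x\big(\uo(x)\uo(x')^*-\ui(x)\ui(x')^*\big)\hat F(x')\,dx' .
\end{gather*}
Thus $b(\omega)$ and $\tilde b(\omega)$ are spinors on $\Sp$. We have $U=\uo b$ to the left of $I_0$ and $U=u\tilde b$ to the right of $I_0$. Let $\vartheta_-(x)$ be a smooth cutoff which equals $1$ near $-\infty$ and $0$ near $x_\infty$.

\begin{prop}\label{prop:rep}
Let $F$ be a source of size $n$ with time scale $T$. Its advanced solution is $\psi=(2\pi)^{-1}\int e^{-i\omega t}U\,d\omega$. We have $U=\vartheta_-e^{i\tw x}\be_1b+R$, where
\begin{equation}\label{eq:R}
\nrm{\partial_\omega^kb}_{L^2(d\omega\,d\sigma)}+\nrm{e^{-\kappa x/2}\partial_\omega^kR}_{L^2(d\omega\,dx\,d\sigma)}\le C_ke^{Cn}T^k .
\end{equation}
For every smooth bounded function $\phi$,
\begin{equation}\label{eq:pars}
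\nrm{\phi(H,J)GF}^2=\frac1{2\pi}\int\nrm{\phi(\omega,J)b(\omega)}^2d\omega .
\end{equation}
\end{prop}

\begin{proof}
By \eqref{eq:T}, $|\partial^k(1/c_1)|\le C_ke^{Cn}T^k$. The other factors are bounded in Lemma \ref{lem:jost}, and \eqref{eq:fc} gives \eqref{eq:R}. Since $\uo\uo^*-\ui\ui^*=\sigma_3$, we have $(H_0-\omega\Theta)U=\hat F$. Each $U(\omega)$ is a finite sum of products of a radial function satisfying \eqref{eq:bc} with a smooth spinor. Hence $\psi$ is a strong solution of $L\psi=F$.

The contribution of $R$ tends to $0$ in $\cH$ as $|t|\to\infty$. On the mode $m$, the other term equals $\vartheta_-(x)\check b(t-x)\be_1$ up to a phase, where $\check b(\tau)=(2\pi)^{-1}\int e^{-i\omega\tau}b\,d\omega$. It tends to $0$ as $t\to+\infty$, so $\psi$ is the advanced solution. As $t\to-\infty$ it moves to $x=-\infty$, where $\Theta\to1$. This gives \eqref{eq:pars} for $\phi=1$. The general case follows from $G\phi(i\partial_t,J)=\phi(H,J)G$.
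\end{proof}

\begin{lem}\label{lem:dos}
Let $\lambda_j$ be the eigenvalues of $\cA(\omega)$ on the mode $m$, and let $I'$ be a compact interval. Then
\[
\sum_{m,j}\int 1_{\{|\omega|+|m|+|\lambda_j|\le Cn\}}\,\nrm{u(\cdot\,;\omega,m,\lambda_j)}^2_{L^2(I')}\,d\omega\le C'n^4 .
\]
\end{lem}

\begin{proof}
Let $\Psi$ be the product of $u$ with a normalized eigenspinor. By \eqref{eq:ode} and the ellipticity of $\mathcal D$, $\nrm\Psi_{H^1}\le Cn\nrm\Psi_{L^2}$ on $I'\times\Sp$. So half of its squared norm lies in the span of the first $Cn^3$ eigenfunctions $\phi_i$ of the Neumann Laplacian of $I'\times\Sp$. Apply \eqref{eq:pars} to the source of size $n$ given by $\hat F=n^{-1/2}g_n\phi_i$, with $g=1$ on a large ball. Since $\nrm{GF}\le C\nrm{\jap tF}\le C$, the sum and integral of $|\langle\Psi,\phi_i\rangle|^2$ over our frequencies is $O(n)$. We then sum over $i$.
\end{proof}

\begin{lem}\label{lem:loc}
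Let $f=\chi e^{in\zeta\cdot z}\mathbf s$, where $\chi$ is supported in a chart of the exterior and $\zeta$ ranges over a compact set.
\begin{enumerate}
\item[a)] Let $O_1,O_2,O_3$ be open intervals which contain the values of $\omega,m,\lambda$ on these covectors over $\supp\chi$. If $g=1$ on $O_1\times O_2\times(O_3\cup-O_3)$, then $\nrm{\jap t^k(f-g_nf)}=O(n^{-\infty})$ for all $k$.
\item[b)] If these covectors are nonzero and not null, then $Gf$ and $Sf^t$ are $O(n^{-\infty})$, uniformly in $t\ge0$. For $S$ we assume $\supp\chi\subset\cE$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $B$ be one of the operators $i\partial_t/n$, $J/n$, $\cA^2/n^2$, with scalar semiclassical symbol $B_0$. Let $c$ stay at a positive distance from the values of $B_0$. Repeated division by $(B_0-c)^k$ gives $f=(B-c)^kf_k+O(n^{-k}\jap c^{-k})$, with $f_k=O(\jap c^{-k})$. So the spectral projection of $f$ on $|B-c|\le1/n$ is $O(n^{-k}\jap c^{-k})$. Summing over $c\in n^{-1}\mathbb Z$ proves a) without weight, and interpolation gives the weights. In case b), division by the symbol of $L$ gives $f=Lf_1+O(n^{-\infty})$ with $f_1$ supported in $\supp\chi$, and $G$ and $S$ annihilate $Lf_1^t$.
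\end{proof}

We can now prove the classical decay mentioned in the introduction.

\begin{prop}\label{prop:decay}
Let $r_0>r_+$. For $\psi\in H^1$ supported in a fixed compact set of the exterior,
\[
\nrm{e^{-itH}\psi}_{L^2(r\ge r_0)}\le C\nrm\psi_{H^1}/\log(2+|t|).
\]
\end{prop}

\begin{proof}
Let $\nrm\psi_{H^1}=1$. Then $\psi=Gf$ with $f=i\chi_0(t)\Theta e^{-itH}\psi$, where $\chi_0$ has integral one and small support near $0$. The function $f$ has compact support and is bounded in $H^1$. If $g=1$ near $0$, then $\nrm{G(f-g_nf)}\le C\nrm{\jap t(f-g_nf)}\le C/n$. By \eqref{eq:R}, the norm of $e^{-itH}Gg_nf$ in $r\ge r_0$ is $O(e^{Cn}/|t|)$ for $t<0$. We choose $n=c\log|t|$ with $c$ small. For $t>0$ we use the retarded solution, exchanging $\uo$ and $\ui$.
\end{proof}

\section{The Hawking effect at bounded frequencies}

From now on the state is Hadamard. Followed backwards in time, a source of bounded frequency concentrates on the horizon, where only the Hadamard condition matters. We set $N_{\beta,+}=N_\beta$ and $N_{\beta,-}=1-N_\beta$.

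\begin{prop}\label{prop:low}
Let $F$ be a source of size $n$ with time scale $T$. There is a constant $C$ such that, for all $k$ and all $t\ge T$,
\[
\Big|\nrm{N_\pm^{1/2}SF^t}^2-\nrm{N_{\beta,\pm}^{1/2}GF}^2\Big|\le C_ke^{Cn}(T/t)^k .
\]
\end{prop}

\begin{proof}
In this proof $O(\epsilon)$ denotes a quantity bounded by the right hand side for every $k$. Let $\psi$ be the advanced solution of $F$. For $y\in\R$ define
\[
\phi_\tau(y)=\frac{(2\kappa)^{-1/2}}{2\pi}\int e^{-i\omega(\tau+\eta_0)}\,y_+^\gamma\,b(\omega)\,d\omega .
\]
The Fourier transform of $\psi^\sharp$ in $t^*$ is $e^{-i\omega\eta}e^{i\int p}\diag(A^{-1},1)U$. We have $dy=A^2dx$ and $y=e^{2\kappa x}(1+O(y))$. Hence, by \eqref{eq:R}, this transform differs from $(2\kappa)^{-1/2}e^{-i\omega\eta_0}y^\gamma b\,\be_1$ by a function whose $k$-th derivative in $\omega$ is bounded by $C_ke^{Cn}T^k$ in $L^2(d\omega\,dy\,d\sigma)$. Integrating by parts in $\omega$, we get
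\begin{equation}\label{eq:slab}
\psi^t|_{\Sigma_s}=\phi_{s-t}\,\be_1+O(\epsilon)\qquad\text{in }L^2(\Sigma_s),\quad0\le s\le1 .
\end{equation}

On the mode $m$, $(2\kappa y)^{1/2}\phi_\tau(y)$ equals $\check b(\tau+\eta_0-\kappa^{-1}\log y)$ up to a phase. By \eqref{eq:R}, the part of $\phi_{s-t}$ in $y\ge e^{-\kappa t/2}$ is $O(\epsilon)$. Let $\xi$ be the variable dual to $y$. By the Cauchy-Schwarz inequality, the part of $\phi_{s-t}$ in $|\xi|\le e^{\kappa t/4}$ is then $O(\epsilon)$ too.

Let $\Pi_\pm$ be the projections on $\pm\xi>0$. We have
\begin{equation}\label{eq:gamma}
\int_0^\infty e^{-i\xi y}y^\gamma dy=\Gamma(\gamma+1)e^{\mp i\pi(\gamma+1)/2}|\xi|^{-\gamma-1}\quad\text{for }\pm\xi>0,
\end{equation}
and the squared modulus of the coefficient is $2\pi/(1+e^{\mp\beta\tw})$. Plancherel's formula in the variable $\log|\xi|$ and \eqref{eq:pars} give
\begin{equation}\label{eq:mellin}
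2\nrm{\Pi_\mp\phi_\tau}^2=\nrm{N_{\beta,\pm}^{1/2}GF}^2 .
\end{equation}

Choose $\chi_0\in C_0^\infty(]0,1[)$, nonnegative and of integral one. Choose a cutoff $0\le\chi_1(y)\le1$, equal to $1$ near $0$, such that $\eta'=1$ and $X=K-\partial_y$ is timelike on its support. Put
\[
F_\pm=i\chi_0(t^*)\,\Theta^\sharp\,\chi_1(y)(1-\alpha/2)^{-1/2}\,(\Pi_\pm\phi_{t^*-t})\,\be_1 .
\]
The part of $F^t$ in $t^*\le1$ is $O(\epsilon)$. So \eqref{eq:S2}, \eqref{eq:slab} and the concentration of $\phi_{s-t}$ give $SF^t=SF_++SF_-+O(\epsilon)$. Since $\Theta^\sharp_{11}=2-\alpha$ on $\supp\chi_1$, \eqref{eq:S} gives $\nrm{SF_\pm}\le\sqrt2\nrm{\Pi_\pm\phi_\tau}$.

Let $\varrho(t^*)$ be a Schwartz function with spectrum in $[-1,1]$ which does not vanish on $[0,1]$. Up to $O(\epsilon)$, the function $\varrho\,\Pi_\pm\phi_{t^*-t}$ has its spectrum for $\pm iX$ in $[e^{\kappa t/4}-Cn,\infty[$, which is contained in $[t,\infty[$. Lemma \ref{lem:X} gives $N_\pm^{1/2}SF_\pm=O(\epsilon)$. Therefore
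\[
\nrm{N_\pm^{1/2}SF^t}\le\sqrt2\,\nrm{\Pi_\mp\phi_\tau}+O(\epsilon).
\]
The squares of the two left hand sides add up to $\nrm{SF^t}^2$. By \eqref{eq:slab} with $s=0$, this is $2\nrm{\phi_\tau}^2+O(\epsilon)$. So both squared inequalities are equalities up to $O(\epsilon)$, and \eqref{eq:mellin} concludes the proof.
\end{proof}

\section{Propagation estimates}

This section follows the occupation of high frequency modes over exponentially long times. Modes of positive energy for $K$ stay empty for ever. Superradiant modes become occupied at the time $e^{2\fS}$.

\begin{prop}\label{prop:main}
Let $\zeta_0$ be a future directed null covector at $z_0\in\cE$. Let $\fS=\fS(\zeta_0)$ and $\eps_0>0$. For $\chi$ supported close enough to $z_0$, and uniformly for $\zeta$ close enough to $\zeta_0$, the function $f=\chi e^{in\zeta\cdot z}\mathbf s$ satisfies the following estimates.
\begin{enumerate}
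\item[i)] If $\zeta_0(K)<0$, then $N_+^{1/2}Sf^t=O(n^{-\infty})$ uniformly for $t\ge0$.
\item[ii)] If $\zeta_0(K)\ge0$, then $N_+^{1/2}Sf^t=O(n^{-\infty})$ uniformly for $0\le t\le e^{(2\fS-\eps_0)n}$.
\item[iii)] If $\zeta_0(K)>0$, then $N_-^{1/2}Sf^t=O(n^{-\infty})$ uniformly for $t\ge e^{(2\fS+\eps_0)n}$.
\end{enumerate}
The same statements hold for $\chi e^{-in\zeta\cdot z}\mathbf s$, with $N_+$ and $N_-$ exchanged.
\end{prop}

\begin{proof}
The functions $p_0,\nu,\fs$ refer to $\zeta_0$, and $r_0$ is the radius of $z_0$. Let $\cO$ be a small neighborhood of $(\omega,m,\pm\lambda)(\zeta_0)$. Let $g\in C_0^\infty(\cO)$ equal $1$ near these two points, and put $F=g_nf$. By Lemma \ref{lem:loc}, $f-F=O(n^{-\infty})$ in $L^1_tL^2$ once $\supp\chi$ and $\zeta-\zeta_0$ are small enough. The constants are chosen in this order: radial intervals and a small $\eps>0$, then $\cO$, then the neighborhoods of $z_0$ and $\zeta_0$.

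\smallskip\noindent\underline{Proof of iii).}
Choose $x_+$ with $x_\infty-x_+\le\eps$. At $x_+$, Lemmas \ref{lem:jost} and \ref{lem:sharp} a) give
\[
|\partial^j\uo|\le C_je^{(\fS+\eps)n},\qquad|\partial^ju_\infty|\le C_je^{C\eps n},\qquad|u_\infty|\ge e^{-C\eps n}.
\]
From $c_1=\uo^*\sigma_3u_\infty$ we get $|\partial^jc_1|\le C_je^{(\fS+C\eps)n}$. From $|u_\infty|\le2|c_1||\uo|$ we get $|c_1|\ge e^{-(\fS+C\eps)n}$. So $T=e^{(2\fS+\eps_0/2)n}$ is a time scale if $\eps$ is small. For $k$ large, the error in Proposition \ref{prop:low} is $O(e^{-n})$. Since $\tw\le-cn$ on $n\cO$, the vector $N_{\beta,-}^{1/2}GF$ is exponentially small. This proves iii).

\smallskip
We turn to i) and ii). Let $\psi$ be the advanced solution of $F$. Its norms on $\Sigma_s$ and in $\cH$ are bounded uniformly in time, and its frequencies $(\omega,m)$ are those of $F$. Choose $\chi_0(t^*)\ge0$ of integral one, supported in $t^*>0$ and before a fixed neighborhood of $z_0$. For a bounded function $\vartheta(r)$ put
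\[
\cN(\vartheta)=\nrm{N^{1/2}S(\chi_0\Theta^\sharp\vartheta\psi^t)}\le\sup_{s\in\supp\chi_0}\nrm{\vartheta\psi}_{\Sigma_{s-t}},
\]
where the inequality is \eqref{eq:S}. By \eqref{eq:S2}, applied to the advanced solution of $f^t$, it suffices to prove that $\cN(1)=O(n^{-\infty})$. As before, $\varrho$ denotes a Schwartz function of time with spectrum in $[-1,1]$ and without zeros on the compact set where it is used.

\smallskip\noindent\underline{Step 1: regions where $p_0>0$.}
Let $Z\subset\,]r_+,\infty]$ be a closed interval on which $p_0>0$, and let $\vartheta$ be supported in $Z$. We claim that $\cN(\vartheta)=O(n^{-\infty})$ uniformly in $t$.

If $\cO$ is small, then $\omega-mw(r)\ge cn$ for $r\in Z$ and frequencies in $n\cO$. Cut the part of $Z$ in $r\le R_0$ into finitely many intervals on which a Killing field $X=\partial_t+w(r_i)\partial_\varphi$, with $r_i\in Z$, is timelike. On each of them, $\varrho\vartheta\psi^t$ is bounded in $L^2$, and its spectrum for $iX$ lies in $[cn-1,\infty[$. Lemma \ref{lem:X} gives the claim there. The same argument applies to the rest of $Z$ if $Z$ is bounded. If $\infty\in Z$, then $\omega\ge cn$, and we use (H2) in $r\ge R_0$.

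\smallskip\noindent\underline{Step 2: the horizon.}
Suppose that $\zeta_0(K)<0$, so that $\tw\ge c_0n$ on $n\cO$ for some $c_0>0$. We claim that $\cN(1_{y<3\delta})=O(n^{-\infty})$ uniformly in $t$, if $\delta$ is small. Let
\[
\chi_n(y)=\sqrt{n/\pi}\int_{-1}^1e^{-n(y/\delta-s)^2}ds .
\]
This function is entire, $|\chi_n(y)|\le e^{n(\operatorname{Im}y/\delta)^2}$, and $1-\chi_n=O(e^{-n/4})$ on $[0,\delta/2]$. By Step 1 on $\delta/2\le y\le3\delta$, we only have to estimate $\cN(\chi_n1_{y<3\delta})$. For $y<3\delta$, Proposition \ref{prop:rep} and Lemma \ref{lem:holo} give
\[
\psi^\sharp=\frac{(2\kappa)^{-1/2}}{2\pi}\int e^{-i\omega v}\,y_+^\gamma\,h(y)\,b(\omega)\,d\omega,\qquad\int\nrm b^2d\omega\le C .
\]

Let $\xi\le-4n/\delta$. In the integral $\int_0^{3\delta}e^{-i\xi y}\chi_ny^\gamma h\,dy$ we deform the path to $0\to i\delta\to3\delta+i\delta\to3\delta$. On the new path,
\[
|e^{-i\xi y}\chi_n|\le e^{-\frac34|\xi|\operatorname{Im}y},\qquad|y^\gamma|\le|y|^{-1/2},\qquad|h|\le e^{Cn\sqrt\delta}.
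\]
On the horizontal side the first bound is at most $C_\delta e^{-n}/|\xi|$. On the right side $|\chi_n|\le Ce^{-3n}$. On the imaginary axis $|y^\gamma|\le|y|^{-1/2}e^{-\pi c_0n/2\kappa}$, and replacing $\chi_nh$ by its value at $0$ gains a factor $C_\delta n|y|$ in the above bounds. We obtain
\[
\int_0^{3\delta}e^{-i\xi y}\chi_ny^\gamma h\,dy=\chi_n(0)\,\Gamma(\gamma+1)e^{i\pi(\gamma+1)/2}|\xi|^{-\gamma-1}\be_1+O\big(e^{(C\sqrt\delta-c)n}|\xi|^{-1}\big),
\]
where $c>0$ and $C$ do not depend on $\delta$. We fix $\delta$ with $C\sqrt\delta\le c/2$. After integration against $e^{-i\omega v}b$, the remainder is exponentially small in $L^2(d\xi\,d\sigma)$. So is the main term, by \eqref{eq:gamma} and Plancherel's formula in $\log|\xi|$. These bounds are uniform in $v$ and in $t$.

Thus the part of $\varrho(v)\chi_n1_{y<3\delta}\psi^t$ in $\xi\le-4n/\delta$ is exponentially small, while the whole function is bounded in $L^2$. Let $X=K-(c_0\delta/16)\partial_y$. On the remaining part, the spectrum of $iX$ lies in $[c_0n/2,\infty[$. By Lemma \ref{lem:K}, $X$ is timelike and future directed near $0\le y\le3\delta$ if $\delta$ is small. Lemma \ref{lem:X} proves the claim.

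\smallskip\noindent\underline{Step 3: flux through an interval.}
Let $\vartheta(r)$ be smooth and vanish on the radial support of $f$, and let $\vartheta'$ be supported in a compact interval $I$. Fix $s_0$ after the support of $f$, so that $\nrm\psi_{\Sigma_{s_0}}=O(n^{-\infty})$. Conservation of the current gives, for $s\le s_0$,
\begin{equation}\label{eq:flux}
\nrm{\vartheta\psi}^2_{\Sigma_s}\le O(n^{-\infty})+C\int_s^{s_0}\nrm\psi^2_{L^2(\Sigma_{s'}\cap I)}\,ds' .
\end{equation}

\smallskip\noindent\underline{Proof of i).}
If $p_0>0$ on $[r_+,\infty]$, Steps 1 and 2 suffice. Otherwise we are in case a) of Lemma \ref{lem:barrier}. Choose compact intervals $I\Subset I'\subset\,]r_0,r_1[$ with $\nu>0$ on $I'$. Let $\vartheta=0$ to the left of $I$ and $\vartheta=1$ to its right. Steps 1 and 2 give $\cN(1-\vartheta)=O(n^{-\infty})$.

Since $\fs=0$ at $r_0$, Lemma \ref{lem:sharp} a) gives $|\ui|\le Ce^{2\eps n}$ on $\supp\chi$. So every coefficient of $\tilde b(\omega)$ on an eigenspinor is $O(e^{2\eps n})$. On $I$ we have $U=u\tilde b$. Plancherel's formula, Lemma \ref{lem:sharp} c) and Lemma \ref{lem:dos} give
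\[
\int_\R\nrm{\psi(t)}^2_{L^2(I)}dt\le Ce^{4\eps n}e^{-2cn}n^4 .
\]
We choose $\eps<c/4$. Then \eqref{eq:flux} gives $\cN(\vartheta)=O(n^{-\infty})$ uniformly in $t$.

\smallskip\noindent\underline{Proof of ii).}
We are in case b) of Lemma \ref{lem:barrier}. Fix $r_2>r_1$ with $\fs(r_2)<\fS$. Given a small $\eps$, choose compact intervals $I$, to the left of $r_2$, and $I'\subset\{\nu>0\}$, to its right, such that $\fs\le\eps$ on $I$ and $\fs\ge\fS-\eps$ on $I'$. Both lie to the left of the source, where $U=\uo b$. Let $\tilde g\in C_0^\infty(\cO)$ equal $1$ on $\supp g$. For $x$ between $I$ and $r_2$, we have $U(x)=\Phi_xU|_{I'}$, where
\[
\Phi_x=\tilde g\Big(\frac\omega n,\frac mn,\frac\lambda n\Big)\,\uo(x)\,\frac{\langle\uo,\cdot\,\rangle_{L^2(I')}}{\nrm\uo^2_{L^2(I')}} .
\]
By Lemma \ref{lem:sharp} a) and b), the derivatives of $\Phi_x$ of order at most four are $O(e^{n(\fs(x)-\fS+C\eps)})$. By \eqref{eq:fc}, $\Phi_x$ acts as a convolution in $t$ whose kernel has an $L^1$ norm of the same size. Hence
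\[
\sup_t\nrm{\psi(t,x)}_{L^2(\Sp)}\le Ce^{n(\fs(x)-\fS+C\eps)} .
\]
For $\eps$ small, $\psi$ is therefore exponentially small at all times between $I$ and $r_2$. Let $\vartheta=1$ to the left of $I$ and $\vartheta=0$ to its right. By \eqref{eq:flux},
\[
\cN(\vartheta)^2\le O(n^{-\infty})+C(1+t)e^{-2n(\fS-C\eps)},
\]
which is $O(n^{-\infty})$ in the stated range if $\eps$ is small. Step 1 applies to $[r_2,\infty]$. This proves ii).

\smallskip
For $\chi e^{-in\zeta\cdot z}\mathbf s$ all frequencies change sign. The proof is the same, with the lower half-plane in Step 2.
\end{proof}

\section{The asymptotic state and its stress-energy tensor}

We now combine the two preceding sections. We work in charts of $\cE$ in which $t$ is a coordinate and $dt\,dx\,d\sigma$ is the Lebesgue measure. We write $e_\zeta=\chi e^{i\zeta\cdot z}\mathbf s$. By \eqref{eq:SG}, the differences $\Lambda_t-\Lambda$ and $\Lambda_t-\Lambda_\beta$ only change sign when $N$ and $N_\beta$ are replaced by $1-N$ and $1-N_\beta$.

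\subsection{Proof of Theorem \ref{th:1}}

Let $n=c\log t$ with $c$ small. For $|\zeta|,|\zeta'|\le n$, Lemma \ref{lem:loc} a), Proposition \ref{prop:low} with $T=e^{Cn}$, and polarization give
\begin{equation}\label{eq:low}
(\Lambda_t-\Lambda_\beta)(e_\zeta,e_{\zeta'})=O(n^{-\infty}).
\end{equation}
A test spinor is a superposition of the $e_\zeta$ with rapidly decreasing coefficients, and $\Lambda_t$, $\Lambda_\beta$ are uniformly bounded on the $e_\zeta$. This proves the first statement.

Suppose now that the cutoffs are supported in $\mathcal T$. There, every future directed null covector has $\zeta(K)<0$. We cover the product of $\supp\chi$ with the unit sphere of covectors by finitely many of the neighborhoods given by Proposition \ref{prop:main} i) and Lemma \ref{lem:loc} b). Then $e_\zeta$ is a finite sum of terms $f$ such that, for one of the two signs, $N_\pm^{1/2}Sf^t=O(|\zeta|^{-\infty})$ uniformly in $t$. By Lemma \ref{lem:loc} and \eqref{eq:pars}, $N_{\beta,\pm}^{1/2}Gf=O(|\zeta|^{-\infty})$ for the same sign. The Cauchy-Schwarz inequality gives
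\[
|(\Lambda_t-\Lambda_\beta)(e_\zeta,e_{\zeta'})|\le C_k(1+|\zeta|+|\zeta'|)^{-k}\qquad\text{for all }t\ge0 .
\]
The left hand side is the modulus of the Fourier transform of the localized kernel. With \eqref{eq:low}, Fourier inversion proves the second statement. \qed

\subsection{Proof of Theorem \ref{th:2}}

Put $\ell=\log t$. We identify the limit of the kernel $W_t$ at the scale $1/\ell$.

\smallskip\noindent\underline{Bounds on the kernel.}
We repeat the covering argument, using also Proposition \ref{prop:main} ii) and the positivity of $\fS$ in Lemma \ref{lem:barrier} b). This gives a constant $C_0$ such that
\[
|W_t(e_\zeta,e_{\zeta'})|\le C_k(|\zeta|+|\zeta'|)^{-k}\qquad\text{if }\max(|\zeta|,|\zeta'|)\ge C_0\ell .
\]
Split a derivative of order $j$ of a Dirac mass smoothly into frequencies $|\zeta|\le2C_0\ell$ and $|\zeta|\ge C_0\ell$. The low frequency part has norm $O(\ell^{3/2+j})$ in $L^1_tL^2$. The terms of $W_t$ containing a high frequency part are $O(1)$. Hence the derivatives of order $j$ of the kernel of $W_t$ are $O(\ell^{3+j})$, locally uniformly. For $z_0\in\cE$, the functions
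\[
\mathcal W_t(Z,Z')=\ell^{-3}W_t(z_0+Z/\ell,\,z_0+Z'/\ell)
\]
are thus bounded in $C^\infty_{\mathrm{loc}}(\R^4\times\R^4)$.

\smallskip\noindent\underline{Scaling limit of the anticommutator.}
For a Schwartz spinor $\phi$ put $f_\phi=\ell^{5/2}\chi\,\phi(\ell(z-z_0))$, where $\chi=1$ near $z_0$. Shrinking $\chi$ changes $f_\phi$ by $O(\ell^{-\infty})$, and $\nrm{Sf_\phi}\le C\nrm\phi_{L^1L^2}$. Let $L_0$ be the principal part of $L$ frozen at $z_0$. It is the massless Dirac operator of the tangent Minkowski space, in a constant frame. Let $G_0$ be the analogue of $G$ for $L_0$. By Fourier transform,
\[
\langle G_0\phi,G_0\phi'\rangle=(2\pi)^{-3}\int\hat\phi(\zeta)^*\,d\mathsf E(\zeta)\,\hat\phi'(\zeta),
\]
where $\hat\phi(\zeta)=\int e^{-i\zeta\cdot Z}\phi\,dZ$. Here $d\mathsf E$ is a positive matrix-valued measure on the null cone, with a smooth density away from $0$ and no mass at $0$. We claim that
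\begin{equation}\label{eq:blow}
\langle Sf_\phi,Sf_{\phi'}\rangle\to\langle G_0\phi,G_0\phi'\rangle\qquad\text{as }\ell\to\infty .
\end{equation}
By density we may assume that $\phi,\phi'$ have compact support. The left hand side is the scalar product of the advanced solutions on a slice just before the supports. After dilation, these solutions solve a symmetric hyperbolic system whose coefficients converge in $C^\infty_{\mathrm{loc}}$ to those of $L_0$. The energy estimate gives \eqref{eq:blow}.

\smallskip\noindent\underline{Identification of the limit.}
Let $\epsilon(\zeta)=\pm1$ on $\pm\fF_{z_0}$ and $\epsilon(\zeta)=0$ elsewhere. Let $\mathcal B$ consist of $0$ and of the null covectors at $z_0$ with $\zeta(K)=0$ or $2\fS(\zeta)=1$. This set is closed, and it is negligible for $d\mathsf E$, because $\fS$ is homogeneous.

Suppose that $\hat\phi$ is supported in a small neighborhood of some $\zeta_0\notin\mathcal B$. Then $f_\phi$ is a superposition of the functions $\chi e^{i\ell\zeta\cdot z}\mathbf s$ with $\zeta$ near $\zeta_0$, with polynomially bounded coefficients. We apply Lemma \ref{lem:loc} b) and Proposition \ref{prop:main} with $n=\ell$ and $t=e^\ell$. Up to $O(\ell^{-\infty})$ we obtain the following.
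\begin{itemize}
\item[-] If $\zeta_0$ is not null, then $Sf_\phi=0$ and $Sf_\phi^t=0$.
\item[-] If $\pm\zeta_0$ is null and future directed and does not belong to $\fF_{z_0}$, then $N_\pm Sf_\phi=0$ and $N_\pm Sf_\phi^t=0$.
\item[-] If $\pm\zeta_0\in\fF_{z_0}$, then $N_\pm Sf_\phi=0$ and $N_\mp Sf_\phi^t=0$.
\end{itemize}
In all cases $W_t(f_\phi,f_{\phi'})=\epsilon(\zeta_0)\langle Sf_\phi,Sf_{\phi'}\rangle+O(\ell^{-\infty})$. By \eqref{eq:blow} and a partition of unity,
\begin{equation}\label{eq:lim}
W_t(f_\phi,f_{\phi'})\to(2\pi)^{-3}\int\epsilon\,\hat\phi^*\,d\mathsf E\,\hat\phi'
\end{equation}
whenever $\hat\phi\in C_0^\infty(\R^4\setminus\mathcal B)$. Such $\phi$ are dense for the seminorm $\nrm{G_0\phi}$. Moreover $\limsup|W_t(f_\phi,f_{\phi'})|\le2\nrm{G_0\phi}\nrm{G_0\phi'}$ by \eqref{eq:blow}. So \eqref{eq:lim} holds for all test spinors. With the bounds on the kernel, we conclude that
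\[
\mathcal W_t(Z,Z')\to(2\pi)^{-3}\int e^{i\zeta\cdot(Z-Z')}\epsilon(\zeta)\,d\mathsf E(\zeta)\qquad\text{in }C^\infty_{\mathrm{loc}} .
\]

The limit is the two-point function, minus that of the vacuum, of the state of the massless Dirac field on the tangent space in which exactly the particles and antiparticles with momentum in $\fF_{z_0}$ are present. There are two helicities for each. The stress-energy tensor of this state is therefore $4(2\pi)^{-3}\int_{\fF_{z_0}}\zeta\otimes\zeta\,d\varsigma_{z_0}$. In $\mathbf T(z_0^t)-\mathbf T(z_0)$, the terms without derivatives of $W_t$ are $O(\ell^3)$. The terms with one derivative, divided by $\ell^4$, converge to the flat expression applied to the limit of $\mathcal W_t$. This proves the formula.

Finally, $K$ is future directed wherever it is causal, since $dt(K)=1$. So $\fF_{z_0}$ is empty if $K$ is causal at $z_0$. If $K$ is spacelike, $\fF_{z_0}$ is a nonempty open subset of the cone. \qed

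\medskip
Corollary \ref{cor} follows from the two theorems and Lemma \ref{lem:K}.

\end{document}
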